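\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Steady flows with anomalous dissipation]{Steady solutions to the Navier-Stokes equations with smooth forces and anomalous dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The zeroth law of turbulence predicts that a fluid driven by a smooth steady force can dissipate energy at a rate which stays positive as the viscosity tends to zero, although its velocity remains bounded. We construct steady solutions with this property in any three dimensional domain, for forces which converge in $C^\infty$. On the three-torus, with a metric which may be arbitrarily close to the flat one, the force can be taken independent of the viscosity. The solutions oscillate across a family of surfaces and vary slowly along them. They are built on a two dimensional problem in which the remaining variable is a parameter.
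\end{abstract}

\maketitle

\section{Introduction}

This article shows how slowly varying solutions can be used to produce stationary flows whose dissipation does not vanish with the viscosity. We begin with the problem and what is known about it. The steady Navier-Stokes system with viscosity $\nu>0$ and force $f$ is
$$
(NS_\nu)\qquad u\cdot\nabla u-\nu\Delta u+\nabla p=f,\qquad \dive u=0 .
$$
On $\T^3=(\R/2\pi\mathbb Z)^3$, or if $u$ has compact support, its rate of energy dissipation is
\begin{equation}\label{energy}
\cE=\nu\|\nabla u\|_{L^2}^2=\int f\cdot u\,dx .
\end{equation}
Kolmogorov's theory assumes that, in a stationary regime driven at large scales, $\cE$ is comparable to the cube of the velocity however small $\nu$ may be (see \cite{frisch}). This is the zeroth law of turbulence. The upper bound is a theorem of C. Doering and C. Foias. They prove it for long time averages, and we quote the steady case.

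\begin{theo}[\cite{df}]\label{thDF}
If $u$ solves $(NS_\nu)$ on $\T^3$ with a smooth divergence free force $f\neq0$, then
$$
\cE\le\frac{\|\nabla f\|_{L^\infty}}{\|f\|_{L^2}}\|u\|_{L^2}^3+\nu\frac{\|\Delta f\|_{L^2}}{\|f\|_{L^2}}\|u\|_{L^2}^2 .
$$
\end{theo}

The question is whether this bound is attained: are there stationary solutions with bounded energy, driven by uniformly smooth forces, for which $\cE$ does not tend to zero with $\nu$? Both constraints matter. The shear flow $u=\nu^{-1}\sin x_2\,e_1$ has a fixed force but unbounded energy. The flow $u=\sin(kx_2)e_1$ with $\nu k^2=1$ is bounded and has $\cE\sim1$, but its force acts directly at the viscous scale. In two dimensions the answer is negative, because the enstrophy balance gives $\cE^2\le\nu\|\Delta f\|_{L^2}\|u\|^3_{L^2}$ (see \cite{ad}).

In three dimensions, E. Bru\`e and C. De Lellis \cite{bd} obtained anomalous dissipation on a finite time interval, with forces which depend on time and on $\nu$ and are bounded in $C^\alpha$ for $\alpha<1$. They asked whether these two dependences can be removed. Onsager critical examples are given in \cite{bccds}. C. Johansson and M. Sorella \cite{js} use time independent forces, again with H\"older bounds and on a finite time interval. The closest result we know of is that of A. Cheskidov \cite{cheskidov}, who attains the Doering-Foias bound for long time averages, with time periodic forces converging in H\"older spaces of exponent less than one. All these examples rest on the mixing of a passive scalar by a planar flow which becomes rough, and the forces are not uniformly smooth. Finite time singularities have recently been obtained for the forced Navier-Stokes equations \cite{openai,leiren} and for the Euler equations \cite{abc}. Those results do not concern stationary states, and we do not use them.

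Our starting point is the following theorem of J.-Y. Chemin and I. Gallagher.

\begin{theo}[\cite{cg}]\label{thCG}
Let $(v_0^h,0)$ and $w_0$ be divergence free fields in $H^\infty(\R^3)$, with $v_0^h$ and its derivatives in $L^2(\R;\dot H^{-1}(\R^2))$. For small $\e$, the unforced evolution equation with unit viscosity has a global smooth solution with initial value $(v_0^h+\e w_0^h,w_0^3)(x_h,\e x_3)$.
\end{theo}

In its proof the slow variable becomes a parameter in a two dimensional nonlinear problem. What is left over is small, even though the solution is large, because the structure of $u\cdot\nabla u$ attaches a factor $\e$ to it. We apply this idea with $\e=\sqrt\nu$, and we replace the decaying planar flows of \cite{cg} by waves which are sustained by an instability. This answers the question above.

\begin{theo}\label{thflat}
Let $\mathcal B$ be a ball of $\R^3$. For every small enough $\nu>0$ there is a smooth solution $(u^\nu,p^\nu)$ of $(NS_\nu)$ with force $f^\nu$, all three supported in a fixed compact subset of $\mathcal B$, such that the following holds as $\nu\to0$.
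\begin{enumerate}
\item There is a smooth field $f$ such that $\|f^\nu-f\|_{C^k}=O(\nu^\kappa)$ for every $k$ and every $\kappa<1/2$.
\item The family $u^\nu$ is bounded in $L^\infty$ and converges weakly to a smooth field $U$.
\item The function $\nu|\nabla u^\nu|^2$ converges weakly to a smooth function $D$, and
$$
\lim_{\nu\to0}\nu\|\nabla u^\nu\|_{L^2}^2=\int D\,dx=\int f\cdot U\,dx>0 .
$$
\end{enumerate}
\end{theo}

A little curvature allows us to remove the dependence of the force on $\nu$ altogether. On a Riemannian manifold we use the usual form of the equations \cite{em}, in which $\Delta u$ stands for $2\dive\Def u$, where $\Def u$ is the symmetric part of $\nabla u$. The dissipation is then $\cE=2\nu\|\Def u\|^2_{L^2}$.

\begin{theo}\label{thfixed}
Let $n$ be any smooth, positive, non constant function on $\T$, and endow $\T^3$ with the metric
$$
g=n(s)\,ds^2+n(s)^{-1}d\theta^2+dz^2 .
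$$
There are a smooth divergence free field $f$ and positive constants $c_0,C_0$ such that, for every small enough $\nu>0$, the system $(NS_\nu)$ with the force $f$ has a smooth solution satisfying
$$
\|u^\nu\|_{L^\infty}\le C_0\quad\hbox{and}\quad 2\nu\|\Def u^\nu\|_{L^2}^2\ge c_0 .
$$
\end{theo}

\noindent{\bf Remarks}
\begin{itemize}
\item Theorem \ref{thflat} applies in every domain, with no-slip or slip boundary conditions. In Theorem \ref{thfixed} the function $n$ may be arbitrarily close to $1$ in $C^\infty$. We do not obtain a force exactly independent of $\nu$ for the flat metric.
\item Steady solutions are their own time averages, so the results apply to long time averages and to stationary statistical solutions. We do not claim that they are stable or typical. There is no cascade: the force works on a smooth mean flow, which feeds waves of length $\sqrt\nu$.
\item Several ingredients are classical. The growth of short waves is governed by the equations of \cite{fv,lh}. That short centrifugal vortices can modify a mean flow at leading order was found by formal asymptotics in \cite{hl}. Oscillations of large amplitude for incompressible flows are studied in \cite{cheverry}, and large slowly varying flows beyond the scaling of Theorem \ref{thCG} in \cite{cgp}. Amplified short waves, with a remainder absorbed in a smooth force, are also a feature of recent blow-up constructions such as \cite{openai}.
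\item Theorem \ref{thflat} shows that Theorem \ref{thDF} is sharp on a compact set of smooth forces. This is the content of the next statement.
\end{itemize}

\begin{prop}
On the flat torus $\T^3$ there are divergence free forces, converging in $C^\infty$ to a non zero limit as $\nu\to0$, and solutions $u^\nu$ of $(NS_\nu)$ with zero mean, such that $\|u^\nu\|_{L^2}\sim1$ and $\cE\sim\|u^\nu\|_{L^2}^3$.
\end{prop}

\begin{proof}
Take $\mathcal B$ inside a period cell and periodize. A compactly supported divergence free field has zero mean. Replacing $f^\nu$ by its Leray projection changes only the pressure and preserves convergence in $C^\infty$. By \eqref{energy} we have $\cE\le\|f^\nu\|_{L^2}\|u^\nu\|_{L^2}$. Both factors are bounded above and $\cE$ has a positive limit, so both are bounded below.
\end{proof}

{\bf Structure of the paper:} In Section \ref{secproof} we reduce Theorem \ref{thflat} to two lemmas. The first one, on the two dimensional problem, is proved in Section \ref{secprofile}, and the second one, on the error, in Section \ref{secerror}. Theorem \ref{thfixed} is proved in Section \ref{secfixed}.

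{\bf Notation:} We write $A\sim B$ if $A/B$ lies between two positive constants independent of $\nu$. For a function $F$ of $(s,Z)\in\T^2$, possibly depending on other variables, $\langle F\rangle$ is its mean in $Z$ and $\Pi F=F-\langle F\rangle$. If $\langle F\rangle=0$, then $\p_Z^{-1}F$ is its primitive with zero mean. The sign $\oint$ denotes integration over $s\in\T$. The monodromy of a linear periodic differential system in $s$ is the map $Y(0)\mapsto Y(2\pi)$.

\section{Proof of Theorem \ref{thflat}}\label{secproof}

We set $\nu=\e^2$. The system is invariant under translations and under
$$
(u,p,f,\nu)\mapsto\bigl(u(\cdot/R),\,p(\cdot/R),\,R^{-1}f(\cdot/R),\,R\nu\bigr),
$$
so it is enough to find solutions supported in some fixed compact set.

Let $(r,\theta,x_3)$ be cylindrical coordinates, and define $y\in\,]0,1/2[$ and $s\in\T$ by
$$
\frac{r^2}2=1+\sqrt{2y}\cos s,\qquad x_3=\sqrt{2y}\sin s .
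$$
The level sets of $y$ are tori of revolution. In the coordinates $(y,s,\theta)$ the Lebesgue measure is $dy\,ds\,d\theta$, so that $\dive u=\p_yu^y+\p_su^s+\p_\theta u^\theta$. The Euclidean metric does not depend on $\theta$, and
\begin{equation}\label{metric}
g_{y\theta}=g_{s\theta}=0,\qquad g_{\theta\theta}=r^2,\qquad g_{ss}=n:=2y\Bigl(\frac{\sin^2s}{r^2}+\cos^2s\Bigr).
\end{equation}
We put $m=g^{yy}=|\nabla y|^2>0$. In terms of the covariant components $u_i=g_{ij}u^j$,
\begin{equation}\label{cov}
(u\cdot\nabla u)_i=u^j\p_ju_i-\tfrac12u^ju^k\p_ig_{jk},\qquad(\Delta u)_i=g^{jk}\p_j\p_ku_i+\hbox{terms of order}\le1 .
\end{equation}

A \emph{profile} is a smooth function $F(y,s,Z)$, periodic in $s$ and $Z$. It represents the function $F(y,s,\theta+y/\e)$. The derivatives $\e\p_y$, $\p_s$ and $\p_\theta$ therefore act on profiles as
\begin{equation}\label{rule}
\p_Z+\e\p_y,\qquad\p_s\quad\hbox{and}\quad\p_Z .
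\end{equation}

Let $\Gamma_0(s)$ and $a(y)$ be functions to be chosen. Our unknown is $X=(Y,q,\lam,\mu)$, where $Y=(Y_1,Y_2)$ and $q$ are profiles with zero mean in $Z$, and $\lam,\mu$ are functions of $y$. We write
$$
\alpha=\frac{Y_1}n,\qquad\beta=\frac{Y_2}{r^2},\qquad\Omega=\frac{\lam\Gamma_0}{r^2}+\mu .
$$
With $X$ we associate the pressure $p=\e aq$ and the velocity $u=\bar u+w$, where $\bar u=\lam\p_s+\Omega\p_\theta$ and
\begin{equation}\label{ansatz}
\begin{gathered}
w^s=(\p_Z+\e\p_y)\p_Z^{-1}(a\alpha),\qquad w^\theta=(\p_Z+\e\p_y)\p_Z^{-1}(a\beta),\\
w^y=-\e a\bigl(\p_Z^{-1}\p_s\alpha+\beta\bigr).
\end{gathered}
\end{equation}
By \eqref{rule}, $\bar u$ and $w$ are exactly divergence free. Let $\cN^\e(X)$ be the triple of profiles of the covariant components of $u\cdot\nabla u-\e^2\Delta u+\nabla p$. Since $u^y$ and $p$ carry a factor $\e$, it is a polynomial in $\e$. At $\e=0$ the operator $u^j\p_j$ becomes
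$$
(\lam+a\alpha)\p_s+(\Omega-a\p_Z^{-1}\p_s\alpha)\p_Z ,
$$
the viscous term becomes $m\p_Z^2u_i$, and the pressure appears only in the $y$ component, as $a\p_Zq$. It follows from \eqref{metric} and \eqref{cov} that the $(s,\theta)$ components of $\Pi\cN^0(X)$ are $a(LY+aQ(Y))$, where
\begin{equation}\label{LQ}
\begin{aligned}
LY&=\lam\p_sY+\Omega\p_ZY-m\p_Z^2Y-B[r^2\Omega]Y,\\
Q(Y)&=\Pi\Bigl(\alpha\p_sY-(\p_Z^{-1}\p_s\alpha)\p_ZY-\tfrac12\bigl(\alpha^2\p_sn+\beta^2\p_s(r^2),\,0\bigr)\Bigr),
\end{aligned}
\end{equation}
and
\begin{equation}\label{B}
B[\Gamma]=\begin{pmatrix}0&-\Gamma\,\p_s(r^{-2})\\-n^{-1}\p_s\Gamma&0\end{pmatrix}.
\end{equation}
In the first component of $L$, the two terms $\pm\lam\alpha\p_sn$ have cancelled. No derivative in $y$ is left in \eqref{LQ}, so we have a two dimensional problem with the parameter $y$. We set $y_0=1/8$.

\begin{lemma}\label{lemprofile}
There are $\Gamma_0\in C^\infty(\T)$, $\delta\in\,]0,1/16[$ and smooth functions $\underline Y(y,\tau,s,Z)$, $\underline\lam(y,\tau)$, $\underline\mu(y,\tau)$, defined for $|y-y_0|\le2\delta$ and $0\le\tau\le\delta$, with the following properties.
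\begin{enumerate}
\item For each $(y,\tau)$ we have $\langle\underline Y\rangle=0$, $\underline Y\not\equiv0$, and $(\underline Y,\underline\lam,\underline\mu)$ solves
\begin{equation}\label{2D}
LY+\tau Q(Y)=0 .
\end{equation}
\item Linearize \eqref{2D} at this solution with respect to $(Y,\lam,\mu)$. For any smooth right-hand side $F(y,\tau,s,Z)$ with $\langle F\rangle=0$, the linearized equation has a solution $(\dot Y,\dot\lam,\dot\mu)$ which is smooth in all its variables, with $\langle\dot Y\rangle=0$.
\end{enumerate}
\end{lemma}

Let $J=\,]y_0-\delta,y_0+\delta[$ and $d(y)=\delta^2-(y-y_0)^2$. We choose
$$
a=\delta e^{-1/d}\ \hbox{ on }J,\qquad a=0\ \hbox{ elsewhere}.
$$
As $a$ is flat at the ends of $J$, the profiles $Y$ and $q$ only have to be smooth on $\bar J\times\T^2$; then $w$ and $p$ extend smoothly by zero. Let $\zeta$ be smooth, equal to $1$ on $\bar J$ and supported in $|y-y_0|<2\delta$. We define
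$$
Y_0(y,\cdot)=\underline Y(y,a(y),\cdot),\qquad(\lam_0,\mu_0)(y)=\zeta(y)(\underline\lam,\underline\mu)(y,a(y)).
$$

\begin{lemma}\label{lemerror}
There is a profile $q_0$ such that, with $X_0=(Y_0,q_0,\lam_0,\mu_0)$, the following holds. For every $N\ge1$ there is a family $X^\e$, equal to $X_0$ for $y$ outside a compact subset of $J$, such that for all $k$ and all $\rho<1$,
\begin{equation}\label{est}
\|X^\e-X_0\|_{C^k}=O(\e^\rho)\quad\hbox{and}\quad\|\Pi\cN^\e(X^\e)\|_{C^k}=O(\e^{N+1}).
\end{equation}
The norms are those of profiles, in the variables $(y,s,Z)$.
\end{lemma}

We take these two lemmas for granted and finish the proof.

\medskip
\noindent{\bf Conclusion of the proof of Theorem \ref{thflat}.} Fix $N$, let $u=\bar u+w$ and $p$ be associated with $X^\e$, and define the force by $f^\e=u\cdot\nabla u-\e^2\Delta u+\nabla p$. All these functions are supported in $|y-y_0|\le2\delta$. Let $U$ be the field $\bar u$ associated with $X_0$, let $W=a(\alpha_0\p_s+\beta_0\p_\theta)$, where $\alpha_0,\beta_0$ are associated with $Y_0$, and set
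$$
f=\dive\bigl(U\otimes U+\langle W\otimes W\rangle\bigr).
$$
Taking the mean in $Z$ amounts to averaging over the rotations about the vertical axis, which commutes with $\dive$, $\Delta$ and $\nabla$. Since $w$ and $p$ have zero mean,
$$
\langle f^\e\rangle=\dive\bigl(\bar u\otimes\bar u+\langle w\otimes w\rangle\bigr)-\e^2\Delta\bar u .
$$
The components of this field do not depend on $Z$, so the first estimate in \eqref{est} gives $\|\langle f^\e\rangle-f\|_{C^k(\R^3)}=O(\e^\rho)$ for all $k$ and all $\rho<1$. By \eqref{rule}, a derivative in $\R^3$ costs at most $\e^{-1}$, so the second estimate gives $\|\Pi f^\e\|_{C^N(\R^3)}=O(\e)$.

We can therefore choose a sequence $\e_N$, decreasing to $0$, such that the family built at order $N$ satisfies, for $\e\le\e_N$,
$$
\|f^\e-f\|_{C^N(\R^3)}\le\e^{N/(N+1)}\quad\hbox{and}\quad\|X^\e-X_0\|_{C^2}\le1/N .
$$
We use this family for $\e_{N+1}<\e\le\e_N$. This proves (1). Moreover, by \eqref{rule} and \eqref{ansatz}, we have uniformly on $\R^3$
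$$
u=U+W+o(1)\quad\hbox{and}\quad\e\nabla u=\nabla y\otimes\p_ZW+o(1),
$$
where $W$ is evaluated at $Z=\theta+y/\e$. By the Riemann-Lebesgue lemma, the function represented by a fixed profile $F$ converges weakly to $\langle F\rangle$. Hence (2) holds, and $\e^2|\nabla u|^2$ converges weakly to
$$
D=m\langle|\p_ZW|^2\rangle .
$$
This function is smooth and nonnegative. It is not zero, because $Y_0$ is not zero and has zero mean in $Z$. Passing to the limit in \eqref{energy} gives $\int D=\int f\cdot U$. \hfill$\Box$

\section{The two dimensional problem}\label{secprofile}

In this section we prove Lemma \ref{lemprofile} by a bifurcation argument in the manner of \cite{cr}. We need three preliminary lemmas, which will serve again in Section \ref{secfixed}. The first provides the instability.

\begin{lemma}\label{leminst}
Let $n$ and $r$ be smooth positive functions on $\T$ such that $\p_s(r^{-2})$ and $\p_s(n^{-1})$ are linearly independent. There is a linear combination $\Gamma_*$ of these two functions such that
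\begin{equation}\label{Gstar}
-\oint\Gamma_*\p_s(r^{-2})=\oint\Gamma_*\p_s(n^{-1})=1 .
\end{equation}
For $(t_1,t_2)$ in a compact subset of $]0,\infty[\times\R$ and for small $c>0$, the monodromy of
$$
\p_sY=B[c(t_1\Gamma_*+t_2)]\,Y
$$
has real eigenvalues $e^{\pm\gamma}$, where $\gamma=ct_1+O(c^2)$ in $C^1$ with respect to $(t_1,t_2)$. The eigenvector for $e^\gamma$ is close to $(1,1)$.
\end{lemma}

\begin{proof}
The Gram matrix of the two functions is invertible, which gives $\Gamma_*$. The monodromy is $\mathrm{Id}+cM(c,t_1,t_2)$ with $M$ smooth. By \eqref{B}, \eqref{Gstar} and an integration by parts,
$$
M(0,t_1,t_2)=\oint B[t_1\Gamma_*+t_2]=t_1\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
The eigenvalues $\pm t_1$ of this matrix are real and simple, so they persist smoothly. The monodromy has determinant $1$ because $B$ is trace free.
\end{proof}

\begin{lemma}\label{lemfloquet}
Let $A_h=\lam_h\p_s+C_h(s)$ be a smooth family of periodic $2\times2$ systems, with $\lam_h>0$ and $h$ near $0$ in $\R^j$. Assume that the monodromy of $A_hY=0$ has a simple eigenvalue $e^{\Lambda(h)}$, with $\Lambda$ smooth and $\Lambda(0)=0$. Let $Y_*$ span the periodic kernel of $A_0$, and let a dot denote a directional derivative at $h=0$. If $\dot AY_*$ belongs to the range of $A_0$ on periodic functions, then $\dot\Lambda=0$.
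\end{lemma}

\begin{proof}
There are periodic functions $Y_h$, smooth in $h$ and equal to $Y_*$ at $h=0$, such that $e^{s\Lambda(h)/2\pi}Y_h$ solves the system. This means that $A_hY_h=-\lam_h\Lambda(h)Y_h/2\pi$, and so
$$
\dot AY_*+A_0\dot Y=-\frac{\lam_0\dot\Lambda}{2\pi}Y_* .
$$
It remains to see that $Y_*$ is not in the range of $A_0$. If $A_0V=Y_*$ with $V$ periodic, then $V-sY_*/\lam_0$ solves the homogeneous system. The monodromy thus maps $V(0)$ to $V(0)-2\pi Y_*(0)/\lam_0$, which is impossible since the eigenvalue $1$ is simple.
\end{proof}

We shall work in the spaces
$$
H=H^2(\T^2;\R^2)\quad\hbox{and}\quad\cX=\{Y\in H:\ \p_sY\in H,\ \p_Z^2Y\in H\}.
$$
Recall that $H^2(\T^2)$ is an algebra of continuous functions. Using Fourier series, we see that $\cX\subset H^3$ and that the identity and $\p_Z$ are compact from $\cX$ to $H$.

\begin{lemma}\label{lemP}
Let $\lam>0$ and let $m,b$ be smooth positive functions of $s$. For small $\e\ge0$ the operator $P_\e=1+\lam\p_s-m\p_Z^2-\e^2b\p_s^2$ is invertible, and
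$$
\|P_\e^{-1}F\|_{\cX}+\e^2\|\p_s^2P_\e^{-1}F\|_H\le C\|F\|_H .
$$
The constant is independent of $\e$ and locally uniform in $(\lam,m,b)$. For each $F\in H$ we have $P_\e^{-1}F\to P_0^{-1}F$ in $\cX$ as $\e\to0$.
\end{lemma}

\begin{proof}
Take the $L^2$ scalar product of $P_\e Y=F$ with $Y$, with $-\p_Z^2Y$ and with $\p_sY$, in this order. After integration by parts, the terms containing $b$ are either nonnegative or bounded by $C\e^2$ times $\|Y\|_{L^2}^2$, $\|\p_ZY\|_{L^2}^2$ and $\|\p_sY\|_{L^2}^2$ respectively, so they are absorbed. This bounds $Y$, $\p_Z^2Y$ and $\p_sY$ in $L^2$ by $C\|F\|_{L^2}$, and the equation then bounds $\e^2\p_s^2Y$. The operator $P_\e$ commutes with $\p_Z$, and its commutator with $\p_s$ involves only $\p_Z^2$ and $\e^2\p_s^2$. Differentiating twice gives the estimate in $H$.

On each Fourier mode in $Z$, the operator is an injective periodic ordinary differential operator, hence it is bijective. Finally $(P_\e^{-1}-P_0^{-1})F=\e^2P_\e^{-1}b\p_s^2P_0^{-1}F$ tends to zero for smooth $F$, and for all $F$ by density.
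\end{proof}

\begin{proof}[Proof of Lemma \ref{lemprofile}]
We first study the linear problem at $y=y_0$. By \eqref{metric} we have $n(0)=n(\pi)\ne n(\pi/2)$, whereas $r(0)\ne r(\pi)$. So no non trivial combination of $r^{-2}$ and $n^{-1}$ is constant, and Lemma \ref{leminst} applies. We fix $\Gamma_0=c\Gamma_*$ with $c>0$ small. As $n$ and $r$ are even, $\Gamma_0$ is odd, and therefore $\oint\Omega=2\pi\mu$.

For small $t$, the monodromy of $\p_sY=B[\Gamma_0+tr^2]Y$ has real simple eigenvalues $e^{\pm\gamma(t)}$, with $\gamma(0)>0$. On the mode $e^{ilZ}$ the operator $L$ acts as
$$
\lam\Bigl(\p_s-B\Bigl[\Gamma_0+\frac\mu\lam r^2\Bigr]\Bigr)+il\Omega+l^2m .
$$
The last two terms are scalar, so the eigenvalues of its monodromy are
\begin{equation}\label{mult}
\exp\Bigl(\pm\gamma\Bigl(\frac\mu\lam\Bigr)-\frac1\lam\Bigl(l^2\oint m+2\pi il\mu\Bigr)\Bigr).
\end{equation}
We choose $\lam_*=\gamma(0)^{-1}\oint m$. At $(\lam,\mu)=(\lam_*,0)$ the numbers \eqref{mult} are $e^{(\pm1-l^2)\gamma(0)}$. For $l\neq0$ they equal $1$ only if $l=\pm1$ and the sign is $+$. The kernel of $L$ on real functions with zero mean in $Z$ is thus
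$$
\bigl\{\mathrm{Re}\,(\omega Y_*(s)e^{iZ}):\ \omega\in\C\bigr\}
$$
for some smooth $Y_*\neq0$. Let $\Lambda(\lam,\mu)$ be the exponent in \eqref{mult} for $l=1$ and the sign $+$. At $(\lam_*,0)$,
$$
\p_\lam\Lambda=\lam_*^{-2}\oint m>0\quad\hbox{and}\quad\mathrm{Im}\,\p_\mu\Lambda=-\frac{2\pi}{\lam_*}\ne0 ,
$$
so $d\Lambda$ is an isomorphism from $\R^2$ onto $\C$.

We turn to the nonlinear problem. Let $H_0$ and $\cX_0$ be the subspaces of functions with zero mean in $Z$. Let $Y^0=\mathrm{Re}(Y_*e^{iZ})$, and let $\ell(Y)$ be the multiple of $\iint Y\cdot\overline{Y_*}e^{-iZ}\,ds\,dZ$ for which $\ell(Y^0)=1$. Each term of $Q(Y)$ is a product of two functions of $H^2$ when $Y\in\cX_0$. Hence
$$
\Phi(y,\tau;Y,\lam,\mu)=\bigl(LY+\tau Q(Y),\ \ell(Y)-1\bigr)
$$
is a smooth map with values in $H_0\times\C$, which vanishes at $(y_0,0;Y^0,\lam_*,0)$. Its differential at that point with respect to $(Y,\lam,\mu)\in\cX_0\times\R^2$ is
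$$
(\dot Y,\dot\lam,\dot\mu)\mapsto\bigl(L\dot Y+\dot LY^0,\ \ell(\dot Y)\bigr).
$$
Since $L$ is a compact perturbation of $P_0$, this is a Fredholm operator of index zero. If it vanishes at $(\dot Y,\dot\lam,\dot\mu)$, then the mode $e^{iZ}$ and Lemma \ref{lemfloquet} give $\dot\Lambda=0$, so $\dot\lam=\dot\mu=0$. Then $\dot Y$ is in the kernel of $L$, and $\ell(\dot Y)=0$ gives $\dot Y=0$. The differential is therefore invertible. For small $\delta$ the implicit function theorem provides a solution $(\underline Y,\underline\lam,\underline\mu)$, smooth in $(y,\tau)$ with values in $\cX_0\times\R^2$, along which the differential stays invertible. As $\ell(\underline Y)=1$, we have $\underline Y\not\equiv0$.

For the regularity in $(s,Z)$ we use the translation argument of \cite{angenent}. Let $S_h$ be the translation by $h\in\R^2$. Conjugating $\Phi$ by $S_h$ translates its coefficients and the kernel of $\ell$, which are smooth. The conjugated map is thus smooth in $h$ as well, and near $h=0$ it has a locally unique branch of zeros, smooth in $(y,\tau,h)$. Since $h\mapsto S_h\underline Y$ is continuous in $\cX_0$, this branch is $(S_h\underline Y,\underline\lam,\underline\mu)$. Point evaluations are continuous on $\cX_0$, so $\underline Y$ is smooth in $(y,\tau,s,Z)$. This proves (1).

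In the same way, the conjugate by $S_h$ of the differential is an invertible operator which depends smoothly on $(y,\tau,h)$. Its inverse maps $(S_hF,0)$ to $(S_h\dot Y,\dot\lam,\dot\mu)$, where $(\dot Y,\dot\lam,\dot\mu)$ solves the linearized equation with $\ell(\dot Y)=0$. This proves (2).
\end{proof}

\section{The correctors and the error term}\label{secerror}

In this section we prove Lemma \ref{lemerror}. The only difficulty is that the amplitude $a$ vanishes at the ends of $J$, so that the correctors are singular there. We keep track of this with the class
$$
\cA=\bigl\{d(y)^{-j}F(y,s,Z):\ j\ge0,\ F\in C^\infty(\bar J\times\T^2)\bigr\}.
$$
It is an algebra, stable under $\p_y$, $\p_s$, $\p_Z$, $\Pi$ and $\p_Z^{-1}\Pi$. It contains $a^{(k)}/a$ for every $k$, because $a'/a=d'/d^2$. If $F\in\cA$, then $aF$ is bounded with all its derivatives.

\begin{lemma}\label{lemformal}
There are a smooth profile $q_0$ and correctors $X_j=(Y_j,q_j,\lam_j,\mu_j)$, $j\ge1$, with components in $\cA$, such that for every $N$, on $J\times\T^2$,
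$$
\Pi\cN^\e\Bigl(\sum_{j=0}^N\e^jX_j\Bigr)=\e^{N+1}a\,R_N^\e ,
$$
where $R_N^\e$ is a polynomial in $\e$ with coefficients in $\cA$.
\end{lemma}

\begin{proof}
The terms of $\cN^\e(X)$ which involve only $\bar u$ are removed by $\Pi$. Every other term contains $a$ or one of its derivatives as a factor. Therefore
$$
a^{-1}\Pi\cN^\e(X)=\sum_i\e^iE_i(X).
$$
The sum is finite, and each $E_i(X)$ is made of linear and quadratic expressions in $X$, formed with the operations listed above and with coefficients in $\cA$. By the computation of Section \ref{secproof}, the $(s,\theta)$ components of $E_0(X)$ are $LY+aQ(Y)$. Its $y$ component has the form $\p_Zq+E(Y,\lam,\mu)$, where $E$ has zero mean in $Z$ and coefficients which are smooth on $\bar J\times\T$. We set $q_0=-\p_Z^{-1}E(Y_0,\lam_0,\mu_0)$. By Lemma \ref{lemprofile} (1), we have $E_0(X_0)=0$.

Assume that $X_0,\dots,X_{j-1}$ are known. The coefficient of $\e^j$ vanishes if
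$$
dE_0(X_0)X_j=F_j ,
$$
where $F_j$ is computed from $X_0,\dots,X_{j-1}$, belongs to $\cA$ and has zero mean in $Z$. In the $(s,\theta)$ components $y$ is a parameter, so the left-hand side commutes with multiplication by powers of $d(y)$. We multiply the equation by a power of $d$ which makes $F_j$ smooth, apply Lemma \ref{lemprofile} (2) with $\tau=a(y)$, and divide again. This gives $Y_j,\lam_j,\mu_j$ in $\cA$. The $y$ component then gives $q_j\in\cA$ by an integration in $Z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemerror}]
Let $\chi$ be a smooth function equal to $0$ on $]-\infty,1]$ and to $1$ on $[2,\infty[$. With $l_\e=(\log\e)^2$, we set
$$
X^\e=X_0+\chi\bigl(l_\e d(y)\bigr)\sum_{j=1}^N\e^jX_j .
$$
On the support of the cut-off we have $d^{-1}\le l_\e$. The $C^k$ norm of $X^\e-X_0$ is thus bounded by $\e$ times a power of $l_\e$, which is the first estimate in \eqref{est}. For the second one we distinguish three regions.

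Where $l_\e d\ge2$, the cut-off equals $1$, and Lemma \ref{lemformal} gives the bound $O(\e^{N+1})$ in $C^k$.

Where $0<l_\e d<2$, we have for every $j$
$$
|a^{(j)}|\le C_je^{-1/(2d)}\le C_je^{-(\log\e)^2/4},
$$
which is smaller than any power of $\e$. Each term of $\Pi\cN^\e(X^\e)$, and of its derivatives, contains such a factor. The other factors are bounded, since $X^\e$ is bounded in every $C^k$.

Outside $J$, the fields $w$ and $p$ vanish, and so does $\Pi\cN^\e(X^\e)$.
\end{proof}

\section{A force which does not depend on the viscosity}\label{secfixed}

We now prove Theorem \ref{thfixed}. For the metric $g$, the surfaces $z=\hbox{const}$ are all isometric. The parameter $y$ therefore disappears, and the equations can be solved exactly, the mean flow being one of the unknowns. The volume element is $ds\,d\theta\,dz$. We write $r^2=1/n$, we denote by $K(s)$ the Gauss curvature of these surfaces, and by $\av$ the average over $(s,Z)\in\T^2$.

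\subsection*{The force and the mean flows}
As $n$ is not constant, no non trivial combination of $n$ and $1/n$ is constant, so Lemma \ref{leminst} applies. Let $\Gamma_1=c\Gamma_*$ with $c>0$ small. Then $\av(n'\Gamma_1)=-c/2\pi\ne0$. We define the force by its covariant form
$$
f^\flat=F\,ds+\Gamma_1'(s)\,d\theta,\qquad F=\tfrac12\av(n'\Gamma_1^2).
$$
Adding a gradient makes it divergence free and only changes the pressure. For $\lam$ near $1$ we set
$$
\Gamma_\lam=\frac{\Gamma_1}\lam+\frac{(\lam-\lam^{-1})F}{\av(n'\Gamma_1)},
$$
so that
\begin{equation}\label{meanflow}
\lam\Gamma_\lam'=\Gamma_1'\quad\hbox{and}\quad\tfrac12\av(n'\Gamma_\lam^2)=F .
\end{equation}
We have $\Gamma_\lam/\lam=c(\lam^{-2}\Gamma_*+t_2(\lam))$, with $t_2$ smooth and independent of $c$. By Lemma \ref{leminst}, the monodromy of $\p_sY=B[\Gamma_\lam/\lam]Y$ has eigenvalues $e^{\pm\gamma(\lam)}$, with $\gamma(\lam)=c\lam^{-2}+O(c^2)$ in $C^1$. We fix $c$ so small that
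\begin{equation}\label{transv}
\gamma(1)>0\quad\hbox{and}\quad\gamma'(1)+\gamma(1)=-c+O(c^2)\ne0 ,
\end{equation}
and we put $\sigma_0=\gamma(1)/2\pi$. Given $\nu$, let $k$ be the integer part of $(\sigma_0/\nu)^{1/2}$, and let
$$
\e=1/k,\qquad\sigma=\nu k^2,\qquad Z=kz .
$$
Then $\e\to0$ and $\sigma\to\sigma_0$ as $\nu\to0$.

\subsection*{The equations}
Let $a>0$ be a small constant. We look for a divergence free field, independent of $\theta$, of the form
$$
u^s=\lam+a\p_Z\psi,\qquad u^z=-\e a\p_s\psi,\qquad u_\theta=\Gamma:=\Gamma_\lam+aY_2 .
$$
Here $\psi(s,Z)$ is odd in $Z$ and $Y_2(s,Z)$ is even in $Z$. The operator $u^j\p_j$ is
$$
\cD=(\lam+a\p_Z\psi)\p_s-a\p_s\psi\,\p_Z ,
$$
and the vorticity $\xi=\p_zu_s-\p_su_z$ equals $aY_1/\e$, with
$$
Y_1=n\p_Z^2\psi+\e^2\p_s^2\psi .
$$
Using \eqref{cov} for the inertial term, the $\theta$ component of $\nabla_uu$ is $\cD\Gamma$, its $s$ component is $\cD(nu^s)+\frac12n'(\Gamma^2-(u^s)^2)$, and the curl of its $(s,z)$ part is $\cD\xi+n'\Gamma\p_z\Gamma$. For the viscous term we use that $\p_\theta$ is a Killing field, and that $2\dive\Def u$ is twice the Ricci tensor applied to $u$, minus the nonnegative Hodge Laplacian of $u$. Its covariant components in $s$, $z$ and $\theta$ are
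$$
\p_z\xi+2Knu^s,\qquad-\p_s(\xi/n),\qquad\p_z^2\Gamma+M\Gamma,\quad\hbox{with }M\Gamma=\p_s\bigl(n^{-2}\p_s(n\Gamma)\bigr).
$$

A pressure exists if the $\theta$ equation holds and if the $(s,z)$ part of the equation is an exact form. This means that its curl vanishes and that both its components have zero average. The $z$ component is odd in $Z$, so its average is zero. In view of \eqref{meanflow}, the three remaining conditions read
\begin{align}
&\cD Y_1+n'\Gamma\p_ZY_2-\sigma\bigl(\p_Z^2Y_1+\e^2\p_s^2(Y_1/n)+2\e^2Kn\p_Z^2\psi\bigr)=0,\label{e1}\\
&\cD Y_2+\Gamma_\lam'\p_Z\psi-\sigma\bigl(\p_Z^2Y_2+\e^2MY_2\bigr)=\frac{\sigma\e^2}aM\Gamma_\lam,\label{e2}\\
&\av(n'\Gamma_\lam Y_2)+\frac a2\av\bigl(n'(Y_2^2-(\p_Z\psi)^2)\bigr)=\frac{2\sigma\e^2}a\lam\av(Kn).\label{e3}
\end{align}
Both sides of \eqref{e2} always have zero average. So \eqref{e2} and \eqref{e3} together are equivalent to their sum.

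From now on $\cX$ and $H$ are restricted to pairs $Y=(Y_1,Y_2)$ with $Y_1$ odd and $Y_2$ even in $Z$. The function $\psi=T_\e Y_1$ is determined by $Y_1$, and
\begin{equation}\label{Teps}
\|\p_Z^2T_\e Y_1\|_{H^j}\le C_j\|Y_1\|_{H^j}
\end{equation}
uniformly in $\e\ge0$. For $j=0$ this follows by taking the scalar product with $\p_Z^2\psi$. The general case follows by induction, since commutators with $\p_s$ only involve $\p_Z^2\psi$. As in Lemma \ref{lemP}, $T_\e$ converges strongly to $T_0$ in $H^2$ together with its first two derivatives in $Z$.

The system now takes the form
\begin{equation}\label{abstract}
P_\e Y+R_\e Y+aQ_\e(Y)=\frac{\e^2}aS,\qquad P_\e=1+\lam\p_s-\sigma\p_Z^2-\sigma\e^2n^{-1}\p_s^2 .
\end{equation}
Here $S$ is a smooth function of $(s,\lam,\sigma)$. By \eqref{Teps} and the inclusion $\cX\subset H^3$, the quadratic map $Q_\e$ is bounded from $\cX$ to $H$ uniformly in $\e$. The linear operator $R_\e$ is
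$$
R_\e Y=-Y+\bigl(n'\Gamma_\lam\p_ZY_2,\ \Gamma_\lam'\p_ZT_\e Y_1+\av(n'\Gamma_\lam Y_2)\bigr)+O(\e^2),
$$
where the last term is measured in the norm of operators from $\cX$ to $H$. The operator $R_0$ is compact. Since $\cX$ is compactly embedded in $H$, we have $R_\e\to R_0$ in norm, and the same holds for the derivatives in $\lam$.

\subsection*{The limit operator}
Let $L_\lam=P_0+R_0$, with $\sigma=\sigma_0$. It is a Fredholm operator of index zero, and it preserves each Fourier mode in $Z$. On functions of $s$ alone it acts as $Y_2\mapsto\lam\p_sY_2+\av(n'\Gamma_\lam Y_2)$, which is injective because $\av(n'\Gamma_\lam)\ne0$. For $l\ge1$, write
$$
Y=(-lV_1(s)\sin lZ,\ V_2(s)\cos lZ).
$$
Then $L_\lam$ acts on $V$ as $\lam\p_s+\sigma_0l^2-B[\Gamma_\lam]$, whose monodromy has the eigenvalues
$$
\exp\bigl(\pm\gamma(\lam)-\gamma(1)l^2/\lam\bigr).
$$
At $\lam=1$ these equal $1$ only for $l=1$ and the sign $+$. The kernel of $L_1$ is therefore spanned by one function $Y^0$, and $\p_ZY_2^0\not\equiv0$ by the last assertion of Lemma \ref{leminst}. Let $\ell$ be a continuous linear form with $\ell(Y^0)=1$. The derivative of the corresponding exponent at $\lam=1$ is $\gamma'(1)+\gamma(1)$, which is not zero by \eqref{transv}. By Lemma \ref{lemfloquet}, the map
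\begin{equation}\label{difflimit}
(\dot Y,\dot\lam)\mapsto\bigl(L_1\dot Y+\dot\lam\,\p_\lam L_\lam|_{\lam=1}Y^0,\ \ell(\dot Y)\bigr)
\end{equation}
is injective. It is thus an isomorphism from $\cX\times\R$ onto $H\times\R$.

\medskip
\noindent{\bf Conclusion of the proof of Theorem \ref{thfixed}.} Consider the map from $\cX\times\R$ to itself defined near $(Y^0,1)$ by
$$
\Psi(Y,\lam)=\Bigl(Y+P_\e^{-1}\Bigl(R_\e Y+aQ_\e(Y)-\frac{\e^2}aS\Bigr),\ \ell(Y)-1\Bigr).
$$
Let $(a,\e,\sigma)$ tend to $(0,0,\sigma_0)$ with $\e\le a$. By Lemma \ref{lemP} and the formula $\p_\lam P_\e^{-1}=-P_\e^{-1}\p_sP_\e^{-1}$, the second derivatives of $\Psi$ are uniformly bounded near $(Y^0,1)$. Moreover
$$
\Psi(Y^0,1)\to\bigl(P_0^{-1}L_1Y^0,0\bigr)=0 .
$$
As $P_\e^{-1}$ converges strongly and $R_0$ is compact, $P_\e^{-1}R_\e$ converges in norm to $P_0^{-1}R_0$. The derivative of $\Psi$ in $\lam$ is a single vector, and it converges as well. Hence $d\Psi(Y^0,1)$ converges in norm to the isomorphism \eqref{difflimit}, composed with $P_0^{-1}$ on the first factor. By the contraction principle, $\Psi$ has a zero $(Y,\lam)$ when $(a,\e,\sigma-\sigma_0)$ is small enough and $\e\le a$, and this zero tends to $(Y^0,1)$.

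We now fix $a>0$ small. For every small enough $\nu$ we obtain a solution of \eqref{abstract} such that
$$
\|Y\|_{\cX}+|\lam|\le C\quad\hbox{and}\quad\|\p_ZY_2\|_{L^2}\ge\tfrac12\|\p_ZY^0_2\|_{L^2}>0 .
$$
By Lemma \ref{lemP} we have $Y\in H^4$, so the field $u$ is a classical solution of $(NS_\nu)$ with the force $f$. It is smooth by elliptic regularity. By \eqref{Teps}, it is bounded in $L^\infty$ independently of $\nu$. Finally $2(\Def u)_{\theta z}=\p_z\Gamma$, whence
$$
2\nu\|\Def u\|_{L^2}^2\ge\nu\int_{\T^3}n|\p_z\Gamma|^2=2\pi\sigma a^2\iint n|\p_ZY_2|^2\,ds\,dZ .
$$
The right-hand side is bounded below by a positive constant independent of $\nu$. \hfill$\Box$

\end{document}
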